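\documentclass[a4paper,11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\T}{\mathcal T}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{\textbf{The entrance boundary at infinity of multidimensional diffusions}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the ways in which a diffusion in $\RR^d$, with a confining drift of superlinear power growth, can start from infinity. For every polynomial potential with a positive leading form, the extremal entrance laws are indexed by the deterministic trajectories from infinity that pass an explicit integral test, and each has a Gaussian expansion at small times. For general drifts, under a non-resonance condition that allows chaotic dynamics, the entrance laws are in affine bijection with the Gibbs states of a foliation of the space of deterministic trajectories. As an application we exhibit a phase transition in which the entrance boundary collapses from a three-dimensional manifold to one point. The unique process starting from infinity then has no deterministic speed.
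\end{abstract}

\section{Introduction and main results}

On the half line, a diffusion has at most one way of starting from infinity. Bansaye, Collet, Mart\'inez, M\'el\'eard and San Mart\'in \cite{BCMMS} showed, under mild conditions on the drift, that this process follows a deterministic curve with Gaussian fluctuations of order $\sqrt t$. In $\RR^d$ the deterministic flow has a continuum of trajectories coming from infinity. We ask which of them the diffusion can follow, and whether it has other ways of coming down.

Earlier multidimensional results rely on some stability of the flow. Bansaye \cite{Ba} compares the process with a non-expansive flow and treats two competing species. Kyprianou, Pe\~naloza and Rogers \cite{KPR} study a multitype coalescent whose proportions are attracted by an equilibrium. On the analytic side, Murata \cite{Mu} represents nonnegative solutions of intrinsically ultracontractive equations by integrals over a Martin boundary, which then has to be identified. Here we identify the entrance boundary for flows that may be expanding or chaotic.

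\medskip
Let $B$ be a standard Brownian motion in $\RR^d$, let $b\in\mathcal C^2(\RR^d,\RR^d)$, and consider
\begin{equation}\label{sde}
dX_t=b(X_t)\,dt+dB_t .
\end{equation}
The following hypothesis is in force in the whole paper.

\medskip\noindent
$\HH_1$: There are $p>1$, a positive function $N$ homogeneous of degree $1$ and a field $b_0$ homogeneous of degree $p$, both $\mathcal C^2$ on $\RR^d\setminus\{0\}$, such that for large $|x|$
$$
\langle\nabla N(x),b(x)\rangle\le-|x|^p,\qquad \|D^2b(x)\|\le C|x|^{p-2},
$$
and $\|D^j(b-b_0)(x)\|=o(|x|^{p-j})$ for $j=0,1$.

\medskip
Let $(\F_t)$ be the canonical filtration of $\mathcal C((0,\infty),\RR^d)$. A probability $\PP$ on this space is an \emph{entrance law} if $|X_t|\to\infty$ a.s.\ as $t\downarrow0$ and if, for every $s>0$, given $\F_s$, the path after time $s$ is distributed as the solution of \eqref{sde} started at $X_s$. Equation \eqref{sde} then defines a Brownian motion $B$, with $B_0=0$, as a function of $X$. Every entrance law is a unique mixture of extremal ones, and the extremal ones are those for which the germ $\sigma$-field $\F_{0+}$ is trivial \cite{Dy}. They form the \emph{entrance boundary}.

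Let $\D$ be the set of solutions of $\dot y=b(y)$ on $(0,\infty)$ with $|y_t|\to\infty$ as $t\downarrow0$. They are of order $t^{-\beta}$, where $\beta=1/(p-1)$. In the variables $u=t^\beta y$ and $s=\log t$ they are governed by the \emph{flow at infinity}
$$
\dot u=F(u):=\beta u+b_0(u),\qquad u\in\RR^d\setminus\{0\}.
$$
We denote by $\mathcal R$ its chain recurrent set, that is, the union of its compact internally chain transitive sets. For $y\in\D$, let $\Phi(t,s)=\Phi^y(t,s)$ be the resolvent of $\dot\xi=Db(y_t)\xi$. We consider the test
\begin{equation}\label{test}
\int_0^1\|\Phi^y(1,r)\|^2\,dr<\infty .
\end{equation}
When it holds, we can define the Gaussian process $\zeta^y_t=\int_0^t\Phi^y(t,r)\,dB_r$.

\medskip
Our first result covers all polynomial potentials with a positive leading form, with no assumption on their critical points.

\begin{theorem}\label{th1}
Assume one of the following.
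\begin{itemize}
\item[(a)] $b=-\nabla V$, where $V$ is a polynomial of degree $p+1\ge4$ whose leading form is positive on $\RR^d\setminus\{0\}$.
\item[(b)] $\HH_1$ holds and $\mathcal R$ is finite.
\end{itemize}
For every $y\in\D$ satisfying \eqref{test}, there is a unique solution $X^y$ of \eqref{sde} on $(0,\infty)$ such that
\begin{equation}\label{exp}
X^y_t=y_t+\zeta^y_t+O(t)\quad\text{a.s. as }t\downarrow0 .
\end{equation}
The map that sends $y$ to the law $\PP_y$ of $X^y$ is a bijection from the trajectories satisfying \eqref{test} onto the entrance boundary.
\end{theorem}

We shall see that $\zeta^y_t=O(t^{1/2-\eps})$ for all $\eps>0$, and its covariance is at least of order $t$. So \eqref{exp} contains a strong law of large numbers and a central limit theorem.

\begin{remark}
In Theorem \ref{th1}, $t^\beta y_t$ converges to an equilibrium $u$ of $F$. The test holds if all the eigenvalues of $Db_0(u)$ have real part below $1/2$, and it fails if one has real part above $1/2$. In dimension one it always holds. For
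$$V(x)=\tfrac14(x_1^4-2c\,x_1^2x_2^2+4x_2^4),\qquad 0<c<2,$$
the largest eigenvalue is $c/2$ at the two equilibria of the horizontal axis, and it is below $1/2$ at the six others. Thus the diffusion can follow every trajectory if $c<1$. If $c>1$ it can follow none of those issued from the horizontal directions, although they form an open subset of $\D$.
\end{remark}

For general drifts an extremal process need not follow any single trajectory. To describe it we need some definitions.

\medskip\noindent\textbf{Notation.} Unless stated otherwise, asymptotics in $t$ are taken as $t\downarrow0$. For two paths we write $x\approx x'$ if $|x_t-x'_t|=O(t^{1/2-\eps})$ for every $\eps>0$.

\medskip
Let $A$ be a continuous matrix function on $(0,1]$ with resolvent $\Phi$, and let $a>0$. We say that $A$ has a \emph{dichotomy of type $(\alpha,a)$} if there are projections $\Pi_t$, with $\Pi_t\Phi(t,s)=\Phi(t,s)\Pi_s$, such that the Green function
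$$
G(t,s)=\Phi(t,s)(I-\Pi_s)\ \ (t\ge s),\qquad G(t,s)=-\Phi(t,s)\Pi_s\ \ (t<s)
$$
satisfies, for every $\eps>0$ and all $s,t\in(0,1]$,
\begin{equation}\label{dich}
\|G(t,s)\|\le K_\eps\,s^{-\eps}\,(t/s)^\alpha\,e^{-a|\log(t/s)|}.
\end{equation}
The factor $s^{-\eps}$ allows the non-uniform constants of Pesin theory.

A trajectory $y\in\D$ is \emph{regular} if $Db(y_t)$ has a dichotomy of type $(1/2,a)$ for some $a>0$. The range $E_t(y)$ of $\Pi_t$ then consists of the perturbations that grow faster than the noise. We denote its dimension by $k=k(y)$. An entrance law is \emph{regular} if almost surely $X\approx y$ for some regular $y$, which may be random.

The \emph{leaf} of a regular trajectory is $W(y)=\{y'\in\D:y'\approx y\}$. It consists of regular trajectories, and $\{y'_1:y'\in W(y)\}$ is an immersed manifold of dimension $k$ (Appendix A). Let $\vol_y$ be the measure on $W(y)$ given by the $k$-dimensional volume of this manifold, and set
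$$
J_t(y)=\big|\det\Phi^y(1,t)|_{E_t(y)}\big|,\qquad \Delta(y,y')=\lim_{t\downarrow0}\frac{J_t(y)}{J_t(y')}\quad(y'\in W(y)).
$$
A \emph{Gibbs state} is a probability $\nu$ on the regular trajectories such that, as measures on pairs,
\begin{equation}\label{gibbs}
\nu(dy)\,\Delta(y,y')\,\vol_y(dy')=\nu(dy')\,\vol_{y'}(dy).
\end{equation}
This says that along the leaves $\nu$ has densities proportional to $\Delta(y,\cdot)$. It is the condition of Pesin and Sinai \cite{PS}, except that no invariance under the flow is required.

\begin{theorem}\label{th2}
Assume $\HH_1$. For every regular entrance law $\PP$ there is exactly one Gibbs state $\nu$ that can be coupled with $\PP$ in such a way that $X\approx y$ a.s. The map $\PP\mapsto\nu$ is an affine bijection from the regular entrance laws onto the Gibbs states.

If $k(y)=0$, then $\delta_y$ is a Gibbs state, and it corresponds to the unique solution satisfying \eqref{exp}. A Gibbs state gives mass zero to each leaf of positive dimension.
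\end{theorem}

Regularity is automatic under a condition which only involves the flow at infinity.

\medskip\noindent
$\HH_2$: For every orbit $(u_s)_{s\in\RR}$ in $\mathcal R$, the equation $\dot\xi=\big(Db_0(u_s)-\frac12I\big)\xi$ has no nonzero solution bounded on $\RR$.

\begin{theorem}\label{th3}
Assume $\HH_1$ and $\HH_2$. Then every entrance law is regular, so the entrance boundary is the set of extremal Gibbs states. If there is only one Gibbs state, the law of the solution started at $x$ converges weakly on $\mathcal C((0,\infty),\RR^d)$, as $|x|\to\infty$, to the unique entrance law.
\end{theorem}

The classification thus becomes a question of deterministic ergodic theory. The next result shows that the answer can be very different from the one-dimensional picture.

\begin{theorem}\label{th4}
Let $p>1$ and let $\Lambda$ be the unit tangent bundle of a compact hyperbolic surface. There are an embedding of $\Lambda$ in $\RR^7$ and a family $(b^L)_{L>0}$ of smooth drifts satisfying $\HH_1$ with the following properties.
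\begin{itemize}
\item[(i)] If $L<\beta+\frac12$, the entrance boundary is in bijection with $\Lambda$, and each extremal process satisfies \eqref{exp} for some $y$.
\item[(ii)] If $L>\beta+\frac12$, there is a unique entrance law, which is the limit of the laws started at $x$ as $|x|\to\infty$. Under it, $t^\beta X_t$ converges in distribution to the Liouville measure of $\Lambda$, and $t^\beta|X_t|$ has a non-degenerate limit law.
\end{itemize}
\end{theorem}

We obtain no complete classification when both $\HH_2$ and the assumptions of Theorem \ref{th1} fail. Theorem \ref{th2} then describes only the regular entrance laws.

Several ideas come from elsewhere. The shadowing of orbits with exponentially small errors, and the repulsion from unstable points by noise, are familiar in stochastic approximation \cite{Be,Pe}. Drivas, Mailybaev and Raibekas \cite{DMR} showed that a physical measure can govern the exit from a homogeneous singularity that is randomly regularized in a vanishing ball. In our setting the noise acts at all times and all entrance laws are to be found. The main steps are a Liouville theorem on each leaf (Proposition \ref{liou}) and the exact identity \eqref{star} between $\PP$ and $\nu$.

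\section{The linearized equation}

Let $B$ be a continuous path with $B_0=0$, let $X$ solve \eqref{sde}, and put $Y=X-B$, so that $\dot Y=b(Y+B)$. By $\HH_1$ there is $C_0$ such that
\begin{equation}\label{lyap}
-C_0N(Y_t)^p\le\frac d{dt}N(Y_t)\le-C_0^{-1}N(Y_t)^p\quad\text{when }N(Y_t)\ge C_0(1+|B_t|).
\end{equation}
If $|X_t|\to\infty$ as $t\downarrow0$, integration shows that $|Y_t|$ is of exact order $t^{-\beta}$. For $B=0$ the bounds are uniform, so $\D$ is compact for locally uniform convergence.

The path $U_s=e^{\beta s}Y_{e^s}$ stays in a compact subset of $\RR^d\setminus\{0\}$ as $s\to-\infty$, and $\dot U=F(U)+o(1)$. The limit set of such a path is connected and internally chain transitive \cite[Theorem 5.7]{Be}, hence contained in $\mathcal R$. Moreover
\begin{equation}\label{lin}
t\,Db(Y_t)=Db_0(U_{\log t})+o(1).
\end{equation}

Set $\theta_0=\min(\beta,1)/4$ and $e_t(\xi)=b(y_t+\xi)-b(y_t)-Db(y_t)\xi$. Near $y_t$ we have $\|D^2b\|=O(t^{\beta-1})$. So there is $M$ such that, for $t$ small and $|\xi|\le t^{1/2-\theta_0}$, uniformly in $y\in\D$,
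\begin{equation}\label{nonlin}
\|Db(y_t)\|\le M/t,\qquad|e_t(\xi)|\le t^{\theta_0},\qquad\|De_t(\xi)\|\le Mt^{\beta-1}|\xi|\le t^{-1/2}.
\end{equation}
The same bounds hold along $Y$, for $t$ small depending on the path.

Given a dichotomy of type $(\alpha,a)$, we write $\G^\tau f(t)=\int_0^\tau G(t,r)f_r\,dr$. We call a weight $w>0$ \emph{admissible} if $w(r)/w(t)\le(r/t)^\alpha e^{a|\log(r/t)|}$ for all $r,t$. The powers $t^\lambda$ with $|\lambda-\alpha|\le a$ are admissible. The next lemma adapts classical arguments \cite{Co,BV}.

\begin{lemma}\label{green}
Let $A$ have a dichotomy of type $(\alpha,a)$, and let $\sigma>0$.
\begin{itemize}
\item[(i)] If $w$ is admissible and $|f_r|\le r^{\sigma-1}w(r)$ on $(0,\tau]$, then $|\G^\tau f|\le C\tau^{\sigma/2}w$ on $(0,\tau]$, where $C$ does not depend on $w$ or $\tau$.
\item[(ii)] Suppose in addition that $w(t)=t^\lambda$ with $\lambda>\alpha-a$. A solution of $\dot\xi=A\xi+f$ which is $O(t^{\lambda'})$ for some $\lambda'>\alpha-a$ satisfies $\xi=\Phi(\cdot,\tau)\Pi_\tau\xi_\tau+\G^\tau f$.
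\item[(iii)] If $A'_t-A_t=O(t^{\sigma-1})$, then $A'$ has a dichotomy of the same type and rank.
\end{itemize}
\end{lemma}

\begin{proof}
(i) We have $\|G(t,r)\|w(r)\le K_\eps r^{-\eps}w(t)$. Take $\eps=\sigma/2$ and integrate.

(ii) The difference $\chi$ of the two sides solves the homogeneous equation, and $\Pi_\tau\chi_\tau=0$. So $\chi_\tau=G(\tau,r)\chi_r$, which tends to $0$ as $r\downarrow0$.

(iii) The weight $w_s(t)=(t/s)^\alpha e^{-a|\log(t/s)|}$ is admissible. By (i), for $\tau$ small and all $s<\tau$, the equation
$$\xi=G(\cdot,s)v+\G^\tau((A'-A)\xi)$$
has a solution with $|\xi|\le2K_\eps s^{-\eps}|v|w_s$. It solves $\dot\xi=A'\xi$ away from $s$ and jumps by $v$ at $s$. To the left of $s$ it belongs to the space $E'$ of solutions that are $O(t^{\alpha+a})$. To the right it belongs to the space $F'$ of solutions with $\Pi_\tau\xi_\tau=0$. Thus $E'+F'$ contains all solutions, and $E'\cap F'=\{0\}$ by (ii) and (i). So $\xi=G'(\cdot,s)v$, where $G'$ is the Green function of this splitting. Passing from $(0,\tau]$ to $(0,1]$ only changes the constants.
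\end{proof}

By (ii), for a regular $y$, the space $E_t(y)$ is the set of values at time $t$ of the solutions that are $O(r^{1/2})$. It therefore does not depend on the choice of the dichotomy. By (iii) and \eqref{nonlin}, all the trajectories of a leaf are regular, with the same $a$ and $k$.

\begin{lemma}\label{shadow}
Suppose that $|X_t|\to\infty$, that $B\approx0$, and that $Db(Y_t)$ has a dichotomy of type $(\alpha,a)$. Let $|\lambda-\alpha|<a$ and $\frac12-\theta_0<\lambda<\frac12$. Then $X_t-y_t=O(t^\lambda)$ for some $y\in\D$. If $\alpha=1/2$, then $y$ is regular and $X\approx y$.
\end{lemma}

\begin{proof}
Define $e$ along $Y$, and let $f=b(Y+B)-b(Y)$, which is $O(t^{-1/2-\eps})$ for all $\eps>0$. The path $y=Y+\xi$ solves $\dot y=b(y)$ if $\dot\xi=Db(Y)\xi+e(\xi)-f$. By Lemma \ref{green}(i) and \eqref{nonlin}, the map $\xi\mapsto\G^\tau(e(\xi)-f)$ is a contraction of the ball $\{|\xi_t|\le t^\lambda\}$ for small $\tau$. Its fixed point gives $y$. If $\alpha=1/2$, Lemma \ref{green}(i) applied to this fixed point gives $\xi\approx0$, and (iii) shows that $y$ is regular.
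\end{proof}

We call $y\in\D$ \emph{convergent} if $t^\beta y_t$ has a limit $u$. Then $tDb(y_t)\to Db_0(u)$. By the roughness of exponential dichotomies \cite[Lecture 4]{Co}, applied in the time $\log t$, there is a dichotomy of type $(\alpha,a)$ whenever $[\alpha-a,\alpha+a]$ contains no real part of an eigenvalue of $Db_0(u)$. Its rank is the number of eigenvalues with real part above $\alpha$. The same holds along $Y$ when $U_s$ converges.

\section{The process $X^y$}

We begin with the necessity of the test, which requires no assumption on $y$.

\begin{lemma}\label{nec}
Let $y\in\D$. If $X_t-y_t=o(t^{1/2-\theta_0})$ a.s.\ under some entrance law, then \eqref{test} holds.
\end{lemma}

\begin{proof}
Otherwise there is a vector $w$ such that, for each $t$, the quantity $\sigma_s^2=\int_s^t|\Phi(1,r)^Tw|^2dr$ tends to $\infty$ as $s\downarrow0$. Put $Z_r=\langle w,\Phi(1,r)(X_r-y_r)\rangle$. Then
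$$
Z_t=Z_s+\sigma_s\mathsf Z+\int_s^t\langle\Phi(1,r)^Tw,\,e_r(X_r-y_r)\rangle\,dr,
$$
where $\mathsf Z$ is a standard Gaussian variable independent of $\F_s$. On the event $\Omega_t$ that $|e_r(X_r-y_r)|\le1$ for all $r\le t$, the integral is at most $\sigma_s\sqrt t$ in absolute value. Hence
$$
\PP(\Omega_t)\le\PP(|Z_t|>\sigma_s\sqrt t)+\PP(|Z_s/\sigma_s+\mathsf Z|\le2\sqrt t).
$$
Letting $s\downarrow0$ gives $\PP(\Omega_t)\le2\sqrt t$. But $\PP(\Omega_t)\to1$ by \eqref{nonlin}.
\end{proof}

A dichotomy of positive rank with $\alpha\ge1/2$ gives $\|\Phi(1,r)\|\ge c\,r^{-1/2-a}$, and the test fails. In particular, a regular trajectory passes the test if and only if $k=0$.

\begin{proposition}\label{constr}
Let $y$ be convergent or regular, and assume \eqref{test}. Then $\zeta^y\approx0$ a.s., and there is a unique solution $X^y$ satisfying \eqref{exp}. Its law $\PP_y$ is an extremal entrance law. Distinct such trajectories give distinct laws.
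\end{proposition}

\begin{proof}
By the preceding observation, in both cases
\begin{equation}\label{fwd}
\|\Phi(t,s)\|\le K_\eps s^{-\eps}(t/s)^{1/2}\qquad(s\le t\le1,\ \eps>0).
\end{equation}
In the regular case we use the dichotomy of type $(1/2,a)$, for which $\Pi=0$. In the convergent case we use one with $\frac12-\eps<\alpha+a<\frac12$. Then
\begin{align*}
\Pi_t\zeta_t&=-G(t,1)\int_0^t\Phi(1,r)\,dB_r=O(t^{\alpha+a}),\\
(I-\Pi_t)\zeta_t&=(I-\Pi_t)B_t+\int_0^tG(t,r)Db(y_r)B_r\,dr,
\end{align*}
the second line by integration by parts. With \eqref{dich} and $B\approx0$, this gives $\zeta\approx0$.

Put $\mathcal Vf(t)=\int_0^t\Phi(t,r)f_r\,dr$. By \eqref{fwd}, $\mathcal Vf=o(t)$ if $f=O(t^{\theta_0})$, and a solution of the homogeneous equation which is $O(t)$ vanishes. For any continuous $\varphi=o(t^{1/2-\theta_0})$, the equation
\begin{equation}\label{volt}
\xi=\varphi+\mathcal Ve(\xi)
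\end{equation}
has a unique solution near $0$ with $\xi-\varphi=O(t)$. Indeed, by \eqref{nonlin} and \eqref{fwd}, its right side is a contraction of $\{|\xi_t-\varphi_t|\le t\}$ on a small interval.

Take $\varphi=\zeta$. Then $y+\xi$ solves \eqref{sde} near $0$, and it extends to all times. Conversely, any solution satisfying \eqref{exp} gives a solution of \eqref{volt}, whence uniqueness. The construction is causal, so $X^y$ is adapted to $B$. Thus $\PP_y$ is an entrance law, and it is extremal by Blumenthal's law.

Suppose that $\PP_y=\PP_{y'}$. Since $B$ is a function of $X$, we have $X^y=X^{y'}$ a.s., so $y'-y=\zeta^y-\zeta^{y'}+O(t)$. Changing $B$ into $-B$ and adding, we get $y'-y=O(t)$. Then $y'-y$ solves \eqref{volt} with $\varphi=0$, and it vanishes.
\end{proof}

\section{Proof of Theorem \ref{th1}}

The main point is the following result, which holds under $\HH_1$ alone.

\begin{proposition}\label{conv}
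Let $\PP$ be an extremal entrance law under which $t^\beta X_t$ converges a.s. Then $\PP=\PP_y$ for a convergent $y$ satisfying \eqref{test}.
\end{proposition}

\begin{proof}
The limit $u$ is deterministic. Let $A=Db_0(u)$. Choose an interval $[\lambda-a,\lambda+a]\subset(\frac12-\theta_0,\frac12)$ containing no real part of an eigenvalue of $A$. By Lemma \ref{shadow}, the set
$$\mathcal Y(X)=\{y\in\D:X_t-y_t=O(t^\lambda)\}$$
is a.s.\ nonempty. We first show that it contains a deterministic trajectory.

Let $\mathcal K$ be the compact set of $y\in\D$ such that $|t^\beta y_t-u|\le\eps$ for all $t\le\tau$. If $y,y'\in\mathcal K$, then $\xi=y'-y$ solves $\dot\xi=A\xi/t+f$ with $|f_t|\le\delta|\xi_t|/t$ on $(0,\tau]$, where $\delta\to0$ as $\eps,\tau\to0$. Suppose that $\|\xi\|:=\sup_{t\le\tau}t^{-\lambda}|\xi_t|$ is finite. The Green function of $A/t$ satisfies \eqref{dich} with $\alpha=\lambda$ and without the factor $s^{-\eps}$. The proof of Lemma \ref{green}(ii) therefore gives
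$$\|\xi\|\le C\tau^{-\lambda}|\xi_\tau|+C\delta\|\xi\|.$$
For $\eps$ and $\tau$ small, $\|\xi\|$ is thus bounded by a constant independent of $y$ and $y'$. It follows that $\mathcal Y(X)\cap\mathcal K$ is compact.

This compact set depends only on the germ of $X$. The event that it meets a given closed subset of $\D$ has probability $0$ or $1$, so the set is a.s.\ constant. It is nonempty if $\tau$ is small enough. Fix $y$ in it. This trajectory is convergent, and it satisfies \eqref{test} by Lemma \ref{nec}.

The process $\varphi=X-y-\zeta^y-\mathcal Ve(X-y)$ solves the homogeneous equation and is $O(t^\lambda)$. It is $\F_{0+}$-measurable, hence deterministic. Solving \eqref{volt} with this $\varphi$ gives $y'\in\D$ with $y'=y+\varphi+O(t)$. Therefore
$$X=y'+\zeta^y+O(t).$$
The trajectory $y'$ is convergent, and it satisfies \eqref{test} by Lemma \ref{nec}.

It remains to compare $\zeta^y$ and $\zeta^{y'}$. The difference $\chi=\zeta^{y'}-\zeta^y$ solves $\dot\chi=Db(y')\chi+f$, where $f=(Db(y')-Db(y))\zeta^y=O(t^{\theta_0})$ by \eqref{nonlin}. Hence $\chi-\int_0^\cdot\Phi^{y'}(\cdot,r)f_r\,dr$ solves the homogeneous equation along $y'$. It is deterministic as before, and it is odd in $B$, so it vanishes. Thus $\chi=O(t)$ and $X=X^{y'}$.
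\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
By Propositions \ref{constr} and \ref{conv}, it suffices to show that $U_s$ converges as $s\to-\infty$, including when $B=0$. In case (b), its limit set is a connected subset of a finite set.

In case (a), $\HH_1$ holds with $N$ a multiple of the norm. If $V_0$ is the leading form of $V$, then
$$\dot U=-\nabla\big(V_0-\tfrac\beta2|\cdot|^2\big)(U)+O(e^{\beta s}).$$
A bounded solution of an analytic gradient system with exponentially decaying forcing converges, as a consequence of the \L ojasiewicz inequality \cite{HT}. We apply this in reversed time.
\end{proof}

\section{Entrance measures along a leaf}

An \emph{entrance measure} is a measure on paths, not necessarily finite, with the Markov property required of entrance laws. We show that each leaf carries one such measure, unique up to a constant.

Let $y$ be regular, of type $(1/2,a)$ with $a\le\theta_0$, and of rank $k$. Set
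$$
\theta=\frac a4,\qquad\gamma=\frac\theta{8M+8},\qquad\eta=\frac{a\gamma}{2d+12},\qquad\delta=\frac{a\gamma}2,\qquad t_n=2^{-(1+\gamma)^n}.
$$
For two paths define
$$
D_n(x,x')=\max\Big\{\sup_{m\ge n}\frac{|x_{t_m}-x'_{t_m}|}{t_m^{1/2-\eta}},\ \sup_{r\le t_n}\frac{|x_r-x'_r|}{r^{1/2-\theta}}\Big\}.
$$
Note that $D_n(x,x')\to0$ if $x\approx x'$. Let $\T_n(x,\rho)$ be the tube $\{D_n(\cdot,x)\le\rho\}$. With $\omega_k$ the volume of the unit ball of $\RR^k$, put
$$m_n(y)=\omega_k\,t_n^{k(1/2-\eta)}J_{t_n}(y).$$

\begin{proposition}\label{liou}
There is an entrance measure $\QQ_y$ carried by $\{X\approx y\}$ with the following properties.
\begin{itemize}
\item[(i)] For each $\rho>0$, $\QQ_y(\T_n(y,\rho))\sim\rho^km_n(y)$ as $n\to\infty$. Moreover $\QQ_y(\T_n(x,1))\le(1+o(1))m_n(y)$, uniformly over $x\in\T_n(y,2)$.
\item[(ii)] Every entrance measure carried by $\{X\approx y\}$ and finite on $\T_n(y,1)$ for large $n$ is a multiple of $\QQ_y$.
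\item[(iii)] For $y'\in W(y)$, we have $\QQ_{y'}=\Delta(y',y)\,\QQ_y$.
\end{itemize}
\end{proposition}

The proof rests on one estimate. Fix $\rho>0$ and write
$$\hat X_r=(X_r-y_r)/\sqrt r,\qquad O_n=\{|z|\le\rho t_n^{-\eta}\},\qquad j_n=t_n^{k/2}J_{t_n}(y).$$
For $x\in O_{n+1}$, define a measure on $O_n$ by
$$
L_n(x,dz)=\frac{j_{n+1}}{j_n}\,\PP\big(|\hat X_r|\le\rho r^{-\theta}\text{ on }[t_{n+1},t_n],\ \hat X_{t_n}\in dz\ \big|\ \hat X_{t_{n+1}}=x\big).
$$

\begin{lemma}\label{window}
There are positive continuous functions $h_n,q_n$ on $\RR^d$, independent of $\rho$, such that the following holds for large $n$.
\begin{itemize}
\item[(i)] $h_n\le C$, and $h_nq_n$ is a probability density with mass at most $\exp(-t_n^{-\eta})$ outside $O_n$.
\item[(ii)] The integral of $q_n$ over any ball of radius $R$ is at most $\omega_kR^k$, and $\int_{O_n}q_n\sim\omega_k(\rho t_n^{-\eta})^k$.
\item[(iii)] Identifying $q_n$ with the measure $q_n(z)dz$ on $O_n$, we have for all $x\in O_{n+1}$
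$$\|L_n(x,\cdot)-h_{n+1}(x)q_n\|_{TV}\le Ct_n^\delta\,h_{n+1}(x).$$
\end{itemize}
\end{lemma}

This lemma is proved in Appendix B. It matters that the error in (iii) is proportional to $h_{n+1}(x)$.

\begin{proof}[Proof of Proposition \ref{liou}]
Consider an entrance measure that is finite on the tubes $\T_n(y,\rho)$. Let $j_n\lambda_n$ be the image under $\hat X_{t_n}$ of its restriction to $\T_n(y,\rho)$. The Markov property gives
\begin{equation}\label{rec}
\lambda_n=\lambda_{n+1}L_n .
\end{equation}
Conversely, a sequence of finite positive measures satisfying \eqref{rec} for large $n$ comes from a unique entrance measure carried by $\bigcup_n\T_n(y,\rho)$. To obtain its restriction to $\T_n(y,\rho)$, start the diffusion at time $t_m$ from $j_m\lambda_m$ and impose the constraints of the tube on $[t_m,t_n]$. These measures are consistent in $m$ by \eqref{rec}. Take their projective limit, and then the increasing limit in $n$.

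\smallskip\noindent\emph{Solutions of \eqref{rec}.} For a signed measure $\lambda$ on $O_n$, let $\|\lambda\|_n=\int h_n\,d|\lambda|$. For fixed $n$ this norm is equivalent to total variation. By Lemma \ref{window},
\begin{gather}
\|\lambda L_n-\lambda(h_{n+1})q_n\|_{TV}\le Ct_n^\delta\|\lambda\|_{n+1},\label{rank}\\
\|\lambda L_n\|_n\le(1+Ct_n^\delta)\|\lambda\|_{n+1},\qquad\|q_{n+1}L_n-q_n\|_n\le Ct_n^\delta .\notag
\end{gather}
Since $\sum t_n^\delta<\infty$, the limit $\mu_n=\lim_mq_mL_{m-1}\cdots L_n$ exists, solves \eqref{rec}, and satisfies $\|\mu_n-q_n\|_n\to0$. By \eqref{rank},
\begin{equation}\label{std}
\mu_n=(1+o(1))q_n+o(1)\quad\text{in total variation.}
\end{equation}
The same bounds show, for any sequence $(\lambda_m)$, that
\begin{equation}\label{attr}
\|\lambda_m-cq_m\|_m\to0\quad\Longrightarrow\quad\lambda_mL_{m-1}\cdots L_n\to c\mu_n\quad(m\to\infty).
\end{equation}
Now let $(\lambda_n)$ be a finite positive solution of \eqref{rec}, and let $c_n=\lambda_n(h_n)$. By \eqref{rank}, $c_n=c_{n+1}(1+O(t_n^\delta))$. So $c_n$ has a finite limit $c$, and $\|\lambda_n-cq_n\|_n\to0$. By \eqref{attr}, $\lambda_n=c\mu_n$.

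Let $\QQ_y$ be the entrance measure associated with $(\mu_n)$. We have proved (ii). The measure $\QQ_y$ does not depend on $\rho$. Indeed, the measures $\mu'_m$ built with a smaller radius satisfy $\|\mu'_m-q_m\|_m\to0$. By \eqref{attr} and monotone convergence, the entrance measure they define produces the sequence $(\mu_n)$ on the larger tubes. Now (i) follows from \eqref{std} and Lemma \ref{window}(ii). For its second part we take $\rho=3$, since $\T_n(x,1)\subset\T_n(y,3)$.

\smallskip\noindent\emph{The measure $\QQ_y$ is carried by $\{X\approx y\}$.} Define the increments of $B$ by \eqref{sde}, and fix $n_0$ large. Let $s=2^{-i}$ be small, and choose $n\ge n_0$ with $t_n\le s<t_{n-1}$. By (i), $\QQ_y(\T_n(y,1))\le s^{-C}$. Since $\T_{n_0}(y,1)\subset\T_n(y,1)\in\F_s$, the Markov property gives
$$
\QQ_y\Big(\T_{n_0}(y,1),\ \sup_{s\le r\le2s}|B_r-B_s|>s^{1/2-\eps}\Big)\le Cs^{-C}\exp(-cs^{-2\eps}).
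$$
By the Borel--Cantelli lemma, almost everywhere $B$ has a limit at $0$, which we set equal to $0$, and $B\approx0$. The path $\xi=X-y-B$ is $O(t^{1/2-\theta})$, with $\theta<a$. It solves $\dot\xi=Db(y)\xi+f$ with $f=Db(y)B+e(X-y)=O(t^{-1/2-\eps})$ for all $\eps>0$. Lemma \ref{green} gives $\xi\approx0$.

\smallskip\noindent\emph{Proof of (iii).} We have $D_n(y,y')\to0$. By (i) and (ii), $\QQ_{y'}=c\,\QQ_y$ with $c=\lim m_n(y')/m_n(y)=\Delta(y',y)$.
\end{proof}

\section{Proof of Theorem \ref{th2}}

A set of trajectories is \emph{saturated} if it is a union of leaves. We split the regular trajectories according to $k$ and to the largest $a\in\{\theta_0/i:i\ge1\}$ for which \eqref{dich} holds with $\alpha=1/2$. These countably many classes are saturated, and we may treat them separately.

Measurable means universally measurable. By the Jankov--von Neumann theorem we can choose measurably the projection $\Pi_1$ of a regular trajectory, and also a regular $y\approx X$ from the restriction of $X$ to $(0,s]$. The other objects are obtained from these by limits. We write $W(X)$ and $\vol_X$ for $W(y)$ and $\vol_y$. They depend only on the germ of $X$.

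Put
$$
H_n(X,y)=\frac{\mathbf 1_{\{D_n(X,y)\le1\}}}{m_n(y)},\qquad\mathfrak a_n(X)=\int H_n(X,y)\,\vol_X(dy),\qquad\mathfrak b_n(y)=\int H_n(X,y)\,\QQ_y(dX).
$$
For every regular $y$ and every $X\approx y$, as $n\to\infty$,
\begin{align}
\mathfrak a_n(X)\to1,&\qquad\sup\{\mathfrak a_n(x):x\approx y,\ D_n(x,y)\le1\}\le1+o(1),\label{an}\\
\mathfrak b_n(y)\to1,&\qquad\sup\{\mathfrak b_n(y'):y'\in W(y),\ D_n(X,y')\le1\}\le1+o(1).\label{bn}
\end{align}
The first line is Lemma \ref{volume}. In the second, $D_n(y,y')\le2$ for large $n$, so Proposition \ref{liou} gives
$$\mathfrak b_n(y')\le(1+o(1))\,\Delta(y',y)\,J_{t_n}(y)/J_{t_n}(y').$$
The right side is $1+o(1)$ by \eqref{dist}.

Taking weighted sums of the $H_n$, we can find functions $g,w$, strictly positive on $\{X\approx y\}$, such that
$$\int g(X,y)\,\vol_X(dy)=1,\qquad\int w(X,y)\,\QQ_y(dX)=1.$$
For any given $s>0$, the function $g$ can be chosen $\F_s$-measurable in $X$.

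The bijection will be defined by the identity
\begin{equation}\label{star}
\PP(dX)\,\vol_X(dy)=\nu(dy)\,\QQ_y(dX).
\end{equation}
Integrating against $g$ or $w$ shows that each of $\PP$ and $\nu$ determines the other, and does so linearly.

\medskip\noindent\emph{Step 1: from $\PP$ to $\nu$.} Let $\PP$ be a regular entrance law, and let $\mathbb M$ be the left side of \eqref{star}. Since $\vol_X$ depends only on the germ of $X$, the measure $\mathbb M$ has the Markov property in $X$, with $y$ as a frozen parameter.

Let $\mathcal A$ be a set of trajectories on which the constant $K_{\theta/4}$ of \eqref{dich} is bounded. The bound in \eqref{an} is uniform over $y\in\mathcal A$. Hence $\int_{\{y\in\mathcal A\}}H_n\,d\mathbb M\le2$ for large $n$. As $m_n$ is bounded for fixed $n$, the measure $\mathbb M$ is finite on $\{y\in\mathcal A,\ D_n(X,y)\le1\}$.

Disintegrate these finite measures with respect to a measure dominating all their $y$-marginals. For almost every $y$ we obtain a solution of \eqref{rec}, hence a multiple of $\QQ_y$. Covering the class by countably many sets $\mathcal A$, we get \eqref{star} with a $\sigma$-finite $\nu$.

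By \eqref{star}, the measure $\PP(dX)\vol_X(dy)\vol_X(dy')$ can be written in two ways:
$$
\nu(dy)\,\vol_y(dy')\,\QQ_y(dX)=\nu(dy')\,\vol_{y'}(dy)\,\QQ_{y'}(dX).
$$
Use $\QQ_y=\Delta(y,y')\QQ_{y'}$ and integrate in $X$ against $w(X,y')$. This gives \eqref{gibbs}.

\medskip\noindent\emph{Step 2: from $\nu$ to $\PP$.} Given a Gibbs state $\nu$, set $\PP(dX)=\int\nu(dy)\,g(X,y)\,\QQ_y(dX)$. For measurable $f\ge0$, Proposition \ref{liou}(iii) and \eqref{gibbs} give
\begin{align*}
\iint f(X,y')\,\PP(dX)\vol_X(dy')
&=\iiint f(X,y')g(X,y)\,\nu(dy)\Delta(y,y')\vol_y(dy')\,\QQ_{y'}(dX)\\
&=\iiint f(X,y')g(X,y)\,\nu(dy')\vol_{y'}(dy)\,\QQ_{y'}(dX)\\
&=\iint f(X,y')\,\nu(dy')\QQ_{y'}(dX).
\end{align*}
So \eqref{star} holds, and $\PP$ does not depend on the choice of $g$. Choosing $g$ to be $\F_s$-measurable shows that $\PP$ has the Markov property at time $s$. Thus $\PP$ is an entrance measure.

\medskip\noindent\emph{Step 3: $\PP$ and $\nu$ have the same mass.} Denote their total masses by $|\PP|$ and $|\nu|$. Let $I_n$ be the integral of
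$$\frac{H_n(X,y)}{\max\{1,\mathfrak a_n(X),\mathfrak b_n(y)\}}$$
against the measure \eqref{star}. Integrating first in $y$ gives $I_n\le|\PP|$, and integrating first in $X$ gives $I_n\le|\nu|$. By \eqref{an} and \eqref{bn}, the inner integral tends to $1$ pointwise in both cases. Fatou's lemma gives $\liminf I_n\ge\max(|\PP|,|\nu|)$, so $|\PP|=|\nu|$.

Therefore \eqref{star} is an affine bijection between regular entrance laws and Gibbs states. Restricting \eqref{star} to a saturated set $S$, we also get
\begin{equation}\label{sat}
\PP(W(X)\subset S)=\nu(S).
\end{equation}

\medskip\noindent\emph{Step 4: the coupling.} We use an exhaustion argument, as in \cite{Th}. Among the measures $\pi\ll\mathbb M$ whose marginals are bounded by $\PP$ and $\nu$, take a maximal one. Let $f_1\PP$ and $f_2\nu$ be the remaining parts of the marginals. Adding $\min\{f_1(X)g,\,f_2(y)w\}\,\mathbb M$ to $\pi$ respects the constraints. Hence $f_1(X)f_2(y)=0$, $\mathbb M$-a.e.

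Let $S$ be the union of the leaves in which $\{f_2>0\}$ has positive volume. Then $f_1=0$ $\PP$-a.e.\ on $\{W(X)\subset S\}$. By \eqref{star}, $f_2=0$ $\nu$-a.e.\ outside $S$. The measure $\pi$ is carried by $\{X\approx y\}$, so \eqref{sat} gives
$$\int_Sf_2\,d\nu=\int_{\{W(X)\subset S\}}f_1\,d\PP=0.$$
Thus $f_2=0$ a.e., and $\pi$ is a coupling of $\PP$ and $\nu$.

If another Gibbs state $\nu'$ can be coupled with $\PP$ in this way, then $\nu$ and $\nu'$ agree on saturated sets. Let $f=d\nu/d(\nu+\nu')$. Comparing \eqref{gibbs} for $\nu$ and for $\nu+\nu'$, we see that $f(y)=f(y')$ for $(\nu+\nu')(dy)\vol_y(dy')$-almost every pair. So $\{f>1/2\}$ coincides a.e.\ with a saturated set. This forces $f\le1/2$, and then $\nu=\nu'$.

\medskip
Finally, if $k(y)=0$, then $W(y)=\{y\}$ and $\delta_y$ is a Gibbs state. By Proposition \ref{constr} it corresponds to $\PP_y$. If a Gibbs state charges a leaf $W(y)$, its normalized restriction to that leaf gives an entrance law with $X\approx y$ a.s. By Lemma \ref{nec}, $k(y)=0$. \qed

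\section{Proofs of Theorems \ref{th3} and \ref{th4}}

\begin{proof}[Proof of Theorem \ref{th3}]
Fix a path with $B\approx0$ and $|X_t|\to\infty$. In the time $s=\log t$, after dividing the solutions by $\sqrt t$, the linearized equation along $Y$ becomes, by \eqref{lin},
$$\dot\xi=\big(Db_0(U_s)-\tfrac12I+o(1)\big)\xi .$$
We claim that there are $T$ and $s_0$ such that all its solutions satisfy
$$|\xi_s|\le\tfrac12\sup_{|r-s|\le T}|\xi_r|\qquad\text{for all }s\le s_0 .$$
Otherwise there are $s_j\le-2j$ and solutions bounded by $1$ on $[s_j-j,s_j+j]$, with norm larger than $1/2$ at $s_j$. After a shift by $s_j$, a subsequence converges to a nonzero bounded solution along an orbit of $\mathcal R$. This contradicts $\HH_2$.

For an equation with bounded coefficients on a half line, the claimed inequality implies an exponential dichotomy \cite[Lecture 2, Proposition 1]{Co}. So $Db(Y_t)$ has a dichotomy of type $(1/2,a)$, and Lemma \ref{shadow} shows that $X\approx y$ for a regular $y$.

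For the last assertion, \eqref{lyap} bounds the solutions on compact subsets of $(0,\infty)$ in terms of $B$, uniformly in the initial point $x$. Their laws are therefore tight. Any limit as $|x|\to\infty$ solves \eqref{sde}, with the increments of $B$ independent of the past. By the left inequality in \eqref{lyap}, it satisfies $|X_t|\ge ct^{-\beta}$ for small $t$. So it is an entrance law, and there is only one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th4}]
Let $\kappa=\beta+\frac12$. By Whitney's theorem, $\Lambda$ embeds in a smooth star-shaped hypersurface $\Sigma=\{N=1\}$ of $\RR^7$. We choose $N$ so that the Euclidean norm is not constant on $\Lambda$.

\smallskip\noindent\emph{The drift.} Identify a neighbourhood of $\Lambda$ in $\Sigma$ with a disc bundle with fibre coordinate $\mathsf n$, equipped with a metric connection. Take a smooth $f\ge0$ on $\Sigma$, equal to $|\mathsf n|^2$ on this neighbourhood and positive elsewhere, whose critical points outside $\Lambda$ are non-degenerate and are not local minima. This is possible because the complement of the neighbourhood is connected \cite[Theorem 8.1]{Mi}. Choose a metric on $\Sigma$ for which $\nabla f=2\mathsf n$ on the neighbourhood.

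Let $v_0$ be the horizontal lift of the geodesic field of $\Lambda$, cut off by a function of $|\mathsf n|^2$. Thus $v_0$ preserves $f$. Put $v=Lv_0-L'\nabla f$, with $L'$ so large that all the positive eigenvalues of $Dv$ at the isolated critical points exceed $\kappa$. Define
$$b_0(ru)=r^p\big(-\beta u+v(u)\big),\qquad r>0,\ u\in\Sigma,$$
and let $b^L$ be smooth and equal to $b_0$ on $\{N\ge1/2\}$. Then $\langle\nabla N,b_0\rangle=-\beta N^p$, so $\HH_1$ holds with a multiple of $N$. The elements of $\D$ are given, for $t\le1$, by $y_t=t^{-\beta}u_{\log t}$, where $u$ is an orbit of $v$.

\smallskip\noindent\emph{The hypothesis $\HH_2$.} Every compact invariant set of $F$ lies in $\Sigma$, where $F=v$. There $f$ decreases strictly outside its critical set and has finitely many critical values. Hence $\mathcal R$ is contained in the critical set \cite[Proposition 6.4]{Be}.

Along $\Lambda$, the linearization of $F$ is block triangular. Its uniform growth rates are $-1$ in the radial direction, $-2L'$ in the normal directions, and $-L,0,L$ in the tangent directions. At the isolated critical points no eigenvalue has real part $\kappa$. Since $Db_0-\frac12I=DF-\kappa I$, the hypothesis $\HH_2$ holds for $L\ne\kappa$.

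\smallskip\noindent\emph{The Gibbs states.} At each isolated critical point, $Db_0$ has an eigenvalue larger than $1/2$. By Proposition \ref{conv}, no entrance law charges the paths converging to such a point. So the Gibbs states are carried by orbits that approach $\Lambda$ as $s\to-\infty$. As $f$ is non-increasing along orbits, these orbits lie in $\Lambda$. We identify them with their positions $u_0\in\Lambda$.

If $L<\kappa$, then $k=0$ on $\Lambda$. Every probability on $\Lambda$ is a Gibbs state, and (i) follows from Theorems \ref{th2} and \ref{th3}.

If $L>\kappa$, then $k=1$ and the leaves are the unstable horocycles. Let $Z$ generate the horocycle flow $(\mathsf h_r)$. We have
$$J_t(y)=\frac{|Z(u_0)|}{t^{L-\beta}|Z(u_{\log t})|},\qquad\Delta(y,y')=\frac{|Z(u_0)|}{|Z(u_0')|},\qquad\vol_y(dy')=|Z(u'_0)|\,dr,$$
where $u'_0=\mathsf h_ru_0$. So \eqref{gibbs} says that $\nu(du)\,dr$ is invariant under $(u,r)\mapsto(\mathsf h_ru,-r)$. This means that $\nu$ is invariant under the horocycle flow. By Furstenberg's theorem \cite{Fu}, the Liouville measure is the only such probability. It is also invariant under the geodesic flow, so $t^\beta y_t$ has this law for all $t\le1$. Now (ii) follows from Theorem \ref{th3} and the coupling of Theorem \ref{th2}.
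\end{proof}

\appendix
\section{Geometry of the leaves}

Let $y$ be regular, with the parameters of Section 5. Let $W_t(y)$ be the set of $y'\in\D$ such that $|y'_r-y_r|\le r^{1/2-2\theta}$ for all $r\le t$.

\begin{lemma}\label{leaf}
For $t$ small, depending on $y$ only through $K_{\theta/4}$, there is a $\mathcal C^1$ family of trajectories $y^v\in W(y)$, indexed by $v\in E_t(y)$ with $|v|\le t^{1/2-5\theta/2}$, which contains $W_t(y)$. It satisfies
$$
y^v_t=y_t+v+\psi(v),\qquad\psi(0)=0,\qquad\|D\psi\|\le t^{1/5},
$$
$$
|y^v_r-y_r|\le2K_\eps t^{-\eps}(r/t)^{1/2+a}|v|\qquad(r\le t).
$$
The tangent space to $\{y^v_t\}$ at $y^v_t$ is $E_t(y^v)$. The limit $\Delta$ exists, and uniformly over $y'\in W_t(y)$,
\begin{equation}\label{dist}
\Delta(y,y')=\big(1+O(t^{1/5})\big)\,J_t(y)/J_t(y').
\end{equation}
\end{lemma}

\begin{proof}
Consider the equation $\xi=\Phi(\cdot,t)v+\G^te(\xi)$ in the ball of radius $t^{1/2-3\theta}$ for the norm $\sup_{r\le t}(t/r)^{1/2+a}|\xi_r|$. The first term has norm at most $K_\eps t^{-\eps}|v|$. By \eqref{nonlin} and Lemma \ref{green}(i), the second term is a $\mathcal C^1$ function of $\xi$ with Lipschitz constant $Ct^{1/4}$. The fixed point $\xi^v$ gives $y^v=y+\xi^v$ and the stated bounds.

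If $y'\in W_t(y)$, Lemma \ref{green}(ii) shows that $y'-y$ solves the same equation with $v=\Pi_t(y'_t-y_t)$, and $|v|\le t^{1/2-5\theta/2}$. The equation is also a contraction for the weight $r^{1/2-3\theta}$, so $y'=y^v$.

The derivatives of $y^v$ in $v$ solve the linearized equation along $y^v$ and are $O(r^{1/2+a})$. They span a space of dimension $k$, which must therefore be $E_t(y^v)$.

Let $y'\in W_t(y)$. For each $r\le t$ we have $y'\in W_r(y)$, so the angle between $E_r(y')$ and $E_r(y)$ is $O(r^{1/5})$. Now $-\frac d{dr}\log J_r(y)$ is the trace of $Db(y_r)$ composed with the orthogonal projection on $E_r(y)$. By \eqref{nonlin}, the derivatives for $y$ and $y'$ differ by $O(r^{-4/5})$. Integration gives \eqref{dist}.
\end{proof}

Since $W(y)$ is the increasing union of the sets $W_t(y)$ as $t\downarrow0$, it is an immersed manifold. By the area formula,
\begin{equation}\label{area}
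\vol_y(dy')=J_t(y')\,\mathcal H^k(dy'_t),
\end{equation}
where $\mathcal H^k$ is the $k$-dimensional Hausdorff measure.

\begin{lemma}\label{volume}
The estimates \eqref{an} hold. The second one is uniform in $y$ when $K_{\theta/4}$ is bounded.
\end{lemma}

\begin{proof}
Let $t=t_n$ and $R=t^{1/2-\eta}$. By \eqref{area},
$$\mathfrak a_n(x)=(\omega_kR^k)^{-1}\,\mathcal H^k\{y'_t:y'\in W(y),\ D_n(x,y')\le1\}.$$
If $D_n(x,y)\le1$ and $n$ is large, all these $y'$ belong to $W_t(y)$. The map $v\mapsto y^v_t$ is $(1+O(t^{1/5}))$-bi-Lipschitz, so the corresponding set of $v$ has diameter at most $2R(1+o(1))$. The isodiametric inequality gives the upper bound.

Now fix $c<c'<1$. If $|v|\le cR$ and $n$ is large, Lemma \ref{leaf} gives $D_n(y^v,y)\le c'$. Indeed, the contributions to $D_n$ other than that of the time $t_n$ are $O(t^{a\gamma-\eps})$ and $O(t^{\theta-\eta-\eps})$. If $X\approx y$, then $D_n(X,y)\to0$, and therefore $\liminf\mathfrak a_n(X)\ge c^k$.
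\end{proof}

\section{Gaussian estimates}

We prove Lemma \ref{window}. Write $t=t_n$, $u=t_{n+1}=t^{1+\gamma}$ and $\Psi(r,s)=(s/r)^{1/2}\Phi(r,s)$. For large $n$ and $r,s\in[u,t]$, \eqref{nonlin} and \eqref{dich} give
\begin{equation}\label{psi}
\|\Psi(r,s)\|\le t^{-\theta/8},\qquad(s/r)^{1/2}\|G(r,s)\|\le t^{-\eta/4}e^{-a|\log(r/s)|}.
\end{equation}
Note also that $j_{n+1}/j_n=\big|\det\Psi(t,u)|_{E_u}\big|\le t^{-d\theta/8}$.

\medskip\noindent\emph{The linear equation.} We first suppress the nonlinear term $e$ and the constraint on $[u,t]$. Starting from $\hat X_u=x$, we have
$$
\hat X_t=\Psi(t,u)(\Pi_ux+\zeta^+)+\Psi(t,u)(I-\Pi_u)x+\zeta^-,
$$
where
$$
\zeta^+=\int_u^t\Psi(u,r)\Pi_r\frac{dB_r}{\sqrt r}\in E_u,\qquad\zeta^-=\int_u^t\Psi(t,r)(I-\Pi_r)\frac{dB_r}{\sqrt r}\in\ker\Pi_t .
$$
By \eqref{psi}, the covariances of $\zeta^+$ and $\zeta^-$ are at most $Ct^{-\eta/2}$, and their cross-covariance is at most $t^{a\gamma-\eta}$.

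The two covariances are also bounded below, on $E_u$ and $\ker\Pi_t$ respectively. Indeed, for $w\in E_u$ and $r\in[u,2u]$,
$$\langle(\Psi(u,r)\Pi_r)^Tw,\Psi(r,u)w\rangle=|w|^2\quad\text{and}\quad\|\Psi(r,u)\|\le C.$$
The same argument on $[t/2,t]$ applies to $\zeta^-$.

Let $\phi^\pm$ be the densities of $\zeta^\pm$, equal to $1$ if the corresponding space is $\{0\}$. Let $c_n$ be the Jacobian of $z\mapsto(\Pi_tz,(I-\Pi_t)z)$. Define
$$h_{n+1}(x)=\phi^+(\Pi_ux),\qquad q_n(z)=c_n\,\phi^-((I-\Pi_t)z).$$
Then $h_n\le C$, and $h_nq_n$ is a centred Gaussian density with covariance at most $Ct^{-\eta/2}$. This proves (i). The function $q_n$ is invariant under translations by $E_t$. Its restriction to $E_t^\perp$ is the density of the orthogonal projection of $\zeta^-$. This proves (ii).

Let $x\in O_{n+1}$ and $z\in O_n$. The equation $\hat X_t=z$ reads
$$\zeta^+=-\Pi_ux+\Psi(u,t)\Pi_tz,\qquad\zeta^-=(I-\Pi_t)z-\Psi(t,u)(I-\Pi_u)x .$$
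By \eqref{psi}, in each right side the first term is at most $t^{-2\eta}$ and the second is at most $t^{a\gamma-2\eta}$. Dropping the second terms and the cross-covariance changes the logarithm of the joint density of $(\zeta^+,\zeta^-)$ by $O(t^{a\gamma-5\eta})$. So the density of $\hat X_t$ at $z$ is
\begin{equation}\label{dens}
\big(1+O(t^{a\gamma-5\eta})\big)\,\frac{j_n}{j_{n+1}}\,h_{n+1}(x)\,q_n(z).
\end{equation}
We have $\int_{O_n}q_n\le Ct^{-d\eta}$ and $a\gamma-(5+d)\eta\ge\delta$. This proves (iii) for the linear equation without the constraint. We also note that
\begin{equation}\label{low}
h_{n+1}(x)\ge\exp(-Ct^{-4\eta})\qquad\text{on }O_{n+1}.
\end{equation}

\medskip\noindent\emph{The constraint.} For the linear equation,
$$\hat X_r=\Psi(r,u)\Big(x+\int_u^r\Psi(u,s)\frac{dB_s}{\sqrt s}\Big).$$
The martingale in this formula has bracket at most $Ct^{-\theta/4}|\log t|$. By \eqref{psi}, the constraint $|\hat X_r|\le\rho r^{-\theta}$ can only fail if this martingale exceeds $\frac\rho2t^{-7\theta/8}$. This has probability at most $C\exp(-t^{-\theta})$.

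\medskip\noindent\emph{The nonlinear term.} As long as the constraint holds, $|e_r|\le1$ by \eqref{nonlin}. On the event that it holds throughout $[u,t]$, Girsanov's theorem shows that the law of the diffusion has density $\mathcal E=\exp(\mathsf M-\frac12\langle\mathsf M\rangle)$ with respect to the linear law. Here $\mathsf M$ is a martingale stopped when the constraint fails, and $\langle\mathsf M\rangle\le t$.

On $\{|\mathsf M|\le t^{1/4}\}$ we have $\mathcal E=1+O(t^{1/4})$. The complement has probability at most $2\exp(-t^{-1/2}/2)$. The second moment of $\mathcal E$ is at most $e^t$, so by the Cauchy--Schwarz inequality the complement contributes at most $C\exp(-t^{-1/2}/4)$.

Thus $L_n(x,\cdot)$ differs from its unconstrained linear version by a factor $1+O(t^{1/4})$ and by a measure of mass at most $Ct^{-d\theta/8}\exp(-t^{-\theta})$. Since $4\eta<\theta$, \eqref{low} shows that this mass is at most $t^\delta h_{n+1}(x)$. Together with \eqref{dens}, this proves (iii). \qed

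\end{document}
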